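\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\rcal}{\mathcal{R}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\wcal}{\mathcal{W}}
\newcommand{\ftop}{\mathcal{F}_{top}}
\newcommand{\fa}{\mathcal{F}_{a}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\fun}{Fun}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\calg}{CAlg}
\DeclareMathOperator{\ext}{Ext}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
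\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Classifying Rational $G$-Spaces for Compact Lie $G$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We give an algebraic model for the rational homotopy theory of
$G$-spaces, for every compact Lie group $G$. It consists of diagrams of
commutative differential graded algebras over an explicit diagram of
polynomial rings, indexed by an ordinary category of flags of subgroups.
Such models were known for finite groups and for abelian groups.
Over the real numbers, the model of a compact $G$-manifold is a diagram of
Cartan complexes. We deduce that a compact K\"ahler manifold with a
holomorphic Hamiltonian action is formal as a $G$-space.
\end{abstract}

\section{Introduction}

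A map of $G$-spaces is a rational equivalence if it induces an isomorphism on
the rational homology of the $H$-fixed points for every closed subgroup $H$.
For the trivial group, Sullivan \cite{sul} classified nilpotent spaces of
finite type up to rational equivalence by commutative differential graded
algebras. Our aim is to do the same for an arbitrary compact Lie group $G$.

To a flag of closed subgroups $\sigma=(H_0<\dots<H_n)$ we attach a Weyl
group and a polynomial ring,
\[
W_\sigma=\big(N_GH_0\cap\dots\cap N_GH_n\big)/H_0,
\qquad \rcal(\sigma)=H^*(BW_\sigma^0;\qq),
\]
where $W_\sigma^0$ is the identity component. These rings form a diagram
$\rcal$ on an ordinary category with finite sets of morphisms. We prove that
the homotopy theory of rational $G$-spaces with nilpotent fixed sets of finite
type is dual to that of finite type commutative differential graded
$\rcal$-algebras satisfying a base change condition. The fixed sets may be
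disconnected or empty. There is also a version which allows arbitrary
fundamental groups for based $G$-spaces with connected fixed sets.

The model can be used to study group actions on manifolds. For a compact
smooth $G$-manifold, finitely many flags suffice, and over $\rr$ the model can
be written down in terms of differential forms. From this we obtain an
equivariant form of the theorem of Deligne, Griffiths, Morgan and Sullivan
\cite{dgms}. The model of a compact K\"ahler manifold with a holomorphic
Hamiltonian action is quasi-isomorphic to its cohomology. When the fixed
components are nilpotent, the rational $G$-homotopy type can therefore be read
off from the equivariant cohomology rings of the fixed sets.

Here is what was known before. For finite $G$, Barnes \cite{bar} showed that
rational $G$-spectra have a symmetric monoidal algebraic model, assembled from
the Weyl groups of subgroups. Greenlees and his collaborators have carried the
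stable theory to tori \cite{gs} and to non-abelian groups such as $U(2)$
\cite{greu2}. For spaces, Triantafillou \cite{tri} treated finite groups, and
Golasi\'nski \cite{gol} allowed disconnected fixed sets. Scull \cite{scu}
treated the circle, and Mandell and Scull \cite{ms} treated abelian compact
Lie groups. Discrete groups have recently been considered by
Moreno-Fern\'andez and Stonek \cite{mfs}. We know of no earlier model for
$G$-spaces when $G$ is non-abelian of positive dimension.

Formality of K\"ahler $G$-manifolds is due to Fine and Triantafillou \cite{ft}
for finite groups and to Scull \cite{scuform} for the circle. For other
connected groups it was known for the Borel construction, by work of Teleman
\cite{tel} and Lillywhite \cite{lil}. Our results are stated in full in
section \ref{sec:main}.

\section{Outline of the proof}\label{sec:outline}

We first recall why finite groups are accessible. By Elmendorf's theorem
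\cite{elm}, a $G$-space is the same as a presheaf of spaces on the orbit
category $\ocal_G$. If $G$ is finite then $\ocal_G$ is an ordinary category,
and applying Sullivan's forms to each value gives a diagram of algebras.

For a general compact Lie group, the morphisms from $G/H$ to $G/K$ form the
manifold $(G/K)^H$. We cannot simply replace these manifolds by their
cohomology, since homogeneous spaces need not be formal. One can instead record
the action of the Weyl group on $X^H$ by its Borel construction. When $G$ is
abelian, these constructions can be compared using the homomorphisms
$G/H\to G/K$. In general an inclusion $H<K$ gives no homomorphism between the
Weyl groups, in either direction.

The group $W_{(H<K)}$, however, maps to both Weyl groups. So we replace
$\ocal_G$ by a topological category $\ftop$ of flags, from which $\ocal_G$ is
recovered by localisation. Subdividing in this way goes back to S\l omi\'nska
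\cite{slo}, and flags also index Greenlees' stable models \cite{greflag}.
The gain is that every non-empty morphism space of $\ftop$ is a torsor for the
automorphism group of its target. It follows that a diagram on $\ftop$ is the
same as a diagram on the ordinary category $\fa=\pi_0\ftop$, equipped with a
map to a fixed diagram $\bcal$. The values of $\bcal$ are the spaces
$BW_\sigma^0$.

Sullivan's theory now turns $G$-spaces into algebras over the cochains on
$\bcal$. The main step is to replace these cochains by their cohomology
$\rcal$. Each space $BW_\sigma^0$ is formal, but this does not imply that the
diagram is formal. We use Chern--Weil theory. A smooth family of morphisms in
$\ftop$ differs from a constant family by a gauge transformation, and
Chern--Weil forms are invariant under gauge transformations. This gives one
strictly natural quasi-isomorphism for the whole diagram, over $\rr$.

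Finally we descend to $\qq$. Formality can be expressed by the existence of a
certain derivation. This is a linear condition, so it can be transported along
a $\qq$-linear retraction $\rr\to\qq$. No finiteness of the indexing category
is needed.

The last step plays the part of the formality theorem in
\cite[Section 7]{bar}. There the relevant homology lies in degree zero, and a
truncation suffices. Here we must first construct a grading by weights, and we
then truncate each weight separately.

\section{Organisation}\label{sec:organise}

Section \ref{sec:alg} defines the algebraic model. Write $\scal$ for the
$\infty$-category of spaces and $\scal^G$ for that of $G$-spaces. Section
\ref{sec:flags} constructs the functors
\[
\scal^G\simeq\fun(\ocal_G^{\op},\scal)
\hookrightarrow \fun(\ftop,\scal)\simeq\fun(\fa,\scal)_{/\bcal}
\]
and identifies the image. In section \ref{sec:cochains} we apply cochains, and
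in section \ref{sec:compare} we prove that $C^*\bcal\simeq\rcal$:
\[
\big(\fun(\fa,\scal)_{/\bcal}\big)^{\op}\xrightarrow{\ C^*\ }
\fun(\fa^{\op},\calg_\qq)_{C^*\bcal/}\simeq
\fun(\fa^{\op},\calg_\qq)_{\rcal/}.
\]
Section \ref{sec:kahler} treats K\"ahler manifolds, and section
\ref{sec:main} assembles the results. The following diagrams occur throughout.
Here $X$ is a $G$-space, $M$ is a compact smooth $G$-manifold and
$\sigma=(H_0<\dots<H_n)$.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Name & Kind of diagram & Value at $\sigma$\\
\hline\hline
$\bcal$ & spaces & $BW_\sigma^0$\\
$X_h$ & spaces over $\bcal$ & $EW_\sigma^0\times_{W_\sigma^0}X^{H_n}$\\
$\rcal$ & graded $\qq$-algebras & $H^*(BW_\sigma^0;\qq)$\\
$\acal(X)$ & $\rcal$-algebras & cochains on $X_h(\sigma)$\\
$\ccal(M)$ & real algebras & Cartan complex of $W_\sigma^0$ acting on $M^{H_n}$\\
\hline
\end{tabular}
\end{center}

\section{The Algebraic Category}\label{sec:alg}

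From now on $G$ is a compact Lie group and all subgroups are closed. A
\textbf{cdga} is a $\mathbb{Z}$-graded commutative differential graded algebra,
over $\qq$ unless we say otherwise. The differential raises degree, and the
zero algebra is allowed.

\begin{definition}
A \textbf{flag} is a chain $\sigma=(H_0<\dots<H_n)$ of proper inclusions of
subgroups of $G$, with $n\geqslant0$. Its \textbf{top} is $t(\sigma)=H_n$. We
put $N_\sigma=\bigcap_iN_GH_i$ and $W_\sigma=N_\sigma/H_0$.

The topological category $\ftop$ has the flags as its objects. For
$\tau=(K_0<\dots<K_m)$, set
\[
\ftop(\sigma,\tau)=\{K_0g\in K_0\backslash G\ :\
\text{each $K_i$ is a member of }g\sigma g^{-1}\}.
\]
Composition multiplies representatives. The morphism $K_0g$ is
\textbf{top-preserving} if $t(\tau)=g\,t(\sigma)g^{-1}$.
\end{definition}

Composition is well defined: if $L_0h$ is a morphism out of $\tau$, then
$hK_0h^{-1}\subseteq L_0$.

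\begin{lemma}\label{lem:torsor}
We have $\ftop(\sigma,\sigma)=W_\sigma$, and $\ftop(\sigma,\tau)$ is either
empty or a left $W_\tau$-torsor. A morphism $K_0g\colon\sigma\to\tau$
determines a homomorphism $c_g\colon W_\sigma\to W_\tau$ by conjugation. For
each $G$-space $X$ it also determines a $c_g$-equivariant map
$X^{t(\sigma)}\to X^{t(\tau)}$, namely $x\mapsto gx$.
\end{lemma}
\begin{proof}
A subgroup of $G$ is never conjugate to a proper subgroup of itself, so the
members of $\sigma$ are pairwise non-conjugate. Hence the member $g^{-1}K_ig$
of $\sigma$ does not depend on the morphism $K_0g$. Two representatives
therefore differ by an element of $N_\tau$, which gives the first statement.
The rest follows from the inclusions $gN_\sigma g^{-1}\subseteq N_\tau$,
$gH_0g^{-1}\subseteq K_0$ and $K_0\subseteq K_m\subseteq gH_ng^{-1}$.
\end{proof}

\begin{definition}
Let $\fa$ be the ordinary category with the flags as objects and with
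$\fa(\sigma,\tau)=\pi_0\ftop(\sigma,\tau)$. Let $\rcal$ be the contravariant
functor on $\fa$ with $\rcal(\sigma)=H^*(BW_\sigma^0;\qq)$ and with maps
induced by the $c_g$. We regard it as a diagram of cdgas with zero
differential.
\end{definition}

This is well defined because inner automorphisms of a connected group act
trivially on the cohomology of its classifying space. The morphism sets of
$\fa$ are finite. Each $\rcal(\sigma)$ is a polynomial ring on
$\operatorname{rank}W_\sigma$ generators of even degree.

\begin{definition}\label{def:model}
An \textbf{$\rcal$-algebra} is a functor $A$ from $\fa^{\op}$ to cdgas,
together with a map $\rcal\to A$. It is \textbf{quasi-coherent} if
\[
\rcal(\sigma)\otimes^L_{\rcal(\tau)}A(\tau)\longrightarrow A(\sigma)
\]
is a quasi-isomorphism for every top-preserving morphism $\sigma\to\tau$.

A cdga has \textbf{finite type} if it is quasi-isomorphic to a finite, possibly
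empty, product of minimal Sullivan algebras with finitely many generators in
each degree. A diagram has finite type if all its values do.
\end{definition}

Cdgas form a left proper combinatorial model category, with the
quasi-isomorphisms as weak equivalences and the surjections as fibrations
\cite{hin}. Write $\calg_\qq$ for its $\infty$-category. We give diagrams of
cdgas, and $\rcal$-algebras, the projective model structure, in which weak
equivalences and fibrations are defined objectwise. Diagrams on a small
category $\dcal$ then present $\fun(\dcal,\calg_\qq)$, by
\cite[Proposition 1.3.4.25]{ha}. By left properness, $\rcal$-algebras present
$\fun(\fa^{\op},\calg_\qq)_{\rcal/}$. We write $\map_\rcal$ for the derived
mapping spaces.

\begin{example}
If $G$ is finite then $\rcal=\qq$, and $A$ is quasi-coherent when it sends
top-preserving morphisms to quasi-isomorphisms. By Proposition
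\ref{prop:flags} below, such diagrams amount to diagrams of cdgas on
$\ocal_G$, as in \cite{tri}.

If $G$ is a torus then $\fa$ is the poset of flags and
$\rcal(\sigma)=H^*(B(G/H_0);\qq)$.

Let $G=SO(3)$. For the flags $(1)$ and $(1<G)$ we have
$\rcal(\sigma)=\qq[p_1]$, with $p_1$ in degree $4$. For any other flag,
$\rcal(\sigma)=\qq[c]$ with $c$ in degree $2$ if $H_0$ is finite and some
circle normalises every member of $\sigma$. In all remaining cases
$\rcal(\sigma)=\qq$.
\end{example}

\section{$G$-Spaces and Flags}\label{sec:flags}

We regard topological categories as $\infty$-categories. By \cite{elm}, taking
fixed points identifies $\scal^G$ with $\fun(\ocal_G^{\op},\scal)$. There is a
functor
\[
\ell\colon\ftop\to\ocal_G^{\op},\qquad \sigma\mapsto G/t(\sigma),
\]
and composing a $G$-space with $\ell$ gives the diagram
$\sigma\mapsto X^{t(\sigma)}$ of Lemma \ref{lem:torsor}.

For a small $\infty$-category $\ocal$, let $\Delta_{/\ocal}$ be its
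$\infty$-category of simplices $x\colon[n]\to\ocal$. A morphism $x\to y$ is an
order-preserving map $\alpha$ together with an equivalence $x\simeq y\alpha$.
We use the standard fact that the last vertex functor
$\Delta_{/\ocal}\to\ocal$ is the localisation at those morphisms for which
$\alpha$ preserves the largest element; see \cite[Section 2]{hau}.

\begin{proposition}\label{prop:flags}
The functor $\ell$ is the localisation at the top-preserving morphisms. Hence
$\scal^G$ is equivalent to the full subcategory of $\fun(\ftop,\scal)$ on the
diagrams which invert these morphisms.
\end{proposition}
\begin{proof}
Let $\Delta^{nd}\subseteq\Delta_{/\ocal_G}$ be the full subcategory of chains
with no invertible arrow. Every endomorphism in $\ocal_G$ is invertible, so a
composite is invertible only if all its factors are. Thus if
$x\simeq y\alpha$ with $y\in\Delta^{nd}$, the arrow $x(i)\to x(i+1)$ is
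invertible exactly when $\alpha(i)=\alpha(i+1)$. It follows that collapsing the
invertible arrows of a chain is left adjoint to the inclusion of
$\Delta^{nd}$. The unit maps preserve last vertices, and the left adjoint
preserves the class of maps which do so. Therefore $\Delta^{nd}\to\ocal_G$ is
also the localisation at the maps preserving last vertices.

It remains to identify $\Delta^{nd}$ with $\ftop^{\op}$. A flag $\sigma$ gives
the chain of projections $G/H_0\to\dots\to G/H_n$. A morphism
$K_0g\colon\sigma\to\tau$ identifies the chain of $\tau$ with a face of the
chain of $\sigma$, by right multiplication by $g$. This defines a functor
$\ftop^{\op}\to\Delta^{nd}$ over the category of finite non-empty ordinals and
injections. Both sides are right fibrations over that category, the first by
Lemma \ref{lem:torsor}. So we may compare the fibres over $[n]$.

The fibre of $\Delta^{nd}$ is a disjoint union, indexed by sequences of distinct
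conjugacy classes $(H_0),\dots,(H_n)$, of the homotopy orbit spaces of
\[
\prod_{i=0}^nW_GH_i\quad\text{acting on}\quad
\prod_{i=1}^n(G/H_i)^{H_{i-1}}.
\]
For any $H$ and $K$, the Weyl group $W_GH$ has finitely many orbits on
$(G/K)^H$ \cite[Corollary II.5.7]{bre}. Applying this for
$i=n,n-1,\dots,1$ in turn shows that the displayed action has finitely many
orbits. They are compact, hence open. Every chain of orbits is isomorphic to
the chain of a flag $\sigma$, which is unique up to conjugacy, and the
automorphism group of that chain is $W_\sigma$. The fibre is therefore the
disjoint union of the $BW_\sigma$ over conjugacy classes of flags of length
$n$. This is also the fibre of $\ftop^{\op}$.
\end{proof}

Let $\pi\colon\ftop\to\fa$ be the projection, and let $\pi_!$ denote homotopy
left Kan extension along it. Put $\bcal=\pi_!(*)$, and for a $G$-space $X$ put
$X_h=\pi_!(X\circ\ell)$. A map of diagrams $E\to\bcal$ is \textbf{cartesian on}
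a morphism if the corresponding naturality square is a homotopy pullback.

\begin{proposition}\label{prop:borel}
The space $X_h(\sigma)$ is the Borel construction of $W_\sigma^0$ acting on
$X^{t(\sigma)}$. In particular $\bcal(\sigma)=BW_\sigma^0$. The functor
$X\mapsto X_h$ is an equivalence from $\scal^G$ to the full subcategory of
$\fun(\fa,\scal)_{/\bcal}$ on the maps which are cartesian on all
top-preserving morphisms.
\end{proposition}
\begin{proof}
Every component of $\ftop(\sigma,\tau)$ is a $W_\tau^0$-torsor. So
precomposition with any morphism carries each component of a morphism space
homeomorphically onto a component. This says that $\pi$ is a left fibration,
and its fibre over $\sigma$ is $BW_\sigma^0$.

For a left fibration, $\pi_!$ is computed by taking homotopy colimits over the
fibres. Moreover, left fibrations over $\ftop$ are the same as left fibrations
over $\fa$ with a map to $\ftop$. Hence $\pi_!$ gives an equivalence
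$\fun(\ftop,\scal)\simeq\fun(\fa,\scal)_{/\bcal}$. The fibre of
$\pi_!Y(\sigma)\to\bcal(\sigma)$ is $Y(\sigma)$. Thus $Y$ inverts a morphism if
and only if $\pi_!Y\to\bcal$ is cartesian on it. Now apply Proposition
\ref{prop:flags}.
\end{proof}

\section{From Spaces to Cochains}\label{sec:cochains}

Let $\ncal$ be the class of spaces with finitely many components, possibly
none, each of which is nilpotent and has finite-dimensional rational homology
in every degree. Let $\ncal_\qq$ consist of those whose components are
rational. Sullivan's polynomial forms $A_{PL}$ give a functor
$C^*\colon\scal\to\calg_\qq^{\op}$, with right adjoint
$\langle A\rangle=\map(A,\qq)$. We use three classical facts.

\begin{enumerate}
\item[(S1)] For $X\in\ncal$, the unit $X\to\langle C^*X\rangle$ is the
rationalisation $X\to X_\qq$. The adjunction restricts to an equivalence
between $\ncal_\qq$ and the opposite of the $\infty$-category of cdgas of
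finite type.
\item[(S2)] Let $F\to E\to B$ be a fibre sequence with $B\in\ncal$ simply
connected. Then $F\in\ncal$ if and only if $E\in\ncal$. In that case
$F_\qq\to E_\qq\to B_\qq$ is a fibre sequence.
\item[(S3)] In the situation of (S2), with $F\in\ncal$, let $B'\to B$ be a map
from a simply connected space in $\ncal$. Then
$C^*B'\otimes^L_{C^*B}C^*E\to C^*(B'\times_BE)$ is a quasi-isomorphism, where
the pullback is a homotopy pullback.
\end{enumerate}

For connected spaces these are the theorems of Sullivan and
Bousfield--Gugenheim \cite{sul,bg}, the fibre lemma \cite[Chapter II]{hmr} and
the Eilenberg--Moore theorem \cite[Section 15]{fht}. The general case follows
by treating one component at a time. Indeed $C^*$ turns disjoint unions into
products. Also $\langle A_1\times A_2\rangle=\langle A_1\rangle\amalg\langle
A_2\rangle$, because $A_1$ and $A_2$ are the localisations of the product at
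complementary idempotents. In (S2), the components of $F$ and $E$ correspond
since $B$ is simply connected.

\begin{proposition}\label{prop:sullivan}
Let $\dcal$ be a small category, $\wcal$ a set of morphisms of $\dcal$, and
$B\colon\dcal\to\scal$ a diagram of simply connected spaces in $\ncal$.
\begin{enumerate}
\item Let $E\to B$ have all its fibres in $\ncal$, and put
$E_{(\qq)}=B\times_{B_\qq}E_\qq$. Then $E\to E_{(\qq)}$ rationalises each
fibre, and for every diagram $E'\to B$ we have
\[
\map_{/B}(E',E_{(\qq)})\simeq\map_{C^*B/}(C^*E,C^*E').
\]
\item The functor $C^*$ is a contravariant equivalence between the following
two $\infty$-categories. The first consists of the maps $E\to B$ which have
fibres in $\ncal_\qq$ and are cartesian on $\wcal$. The second consists of the
maps $C^*B\to A$ with $A$ of finite type, such that
$C^*B(d)\otimes^L_{C^*B(e)}A(e)\to A(d)$ is a quasi-isomorphism for each
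$d\to e$ in $\wcal$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first claim of (1) is (S2). The adjunction between $C^*$ and
$\langle-\rangle$ extends objectwise to diagrams. So by (S1),
\[
\map_{/B}(E',E_{(\qq)})\simeq\map_{/B_\qq}(E',E_\qq)
\simeq\map_{C^*B/}(C^*E,C^*E').
\]

For (2), suppose first that $\wcal$ is empty. If the fibres of $E$ are rational
then $E\simeq E_{(\qq)}$, so $C^*$ is fully faithful by (1). Its values have
finite type by (S1) and (S2). Conversely, given $C^*B\to A$ with $A$ of finite
type, put $E=B\times_{B_\qq}\langle A\rangle$. By (S1) and (S2), the fibres of
$E$ lie in $\ncal_\qq$ and $E\to\langle A\rangle$ is a rationalisation. Hence
$C^*E\simeq A$ under $C^*B$.

Now let $d\to e$ be any morphism. By (S3), the condition on $A=C^*E$ at this
morphism says that $E(d)\to B(d)\times_{B(e)}E(e)$ is a rational equivalence.
By (S2), this holds if and only if the map on fibres over $B(d)$ is a rational
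equivalence. Those fibres are rational, so this holds if and only if the square
is a homotopy pullback.
\end{proof}

\section{Comparing $C^*\bcal$ and $\rcal$}\label{sec:compare}

We call a diagram of cdgas \textbf{formal} if it is joined to a diagram with
zero differential by a zig-zag of natural quasi-isomorphisms. We show that
$C^*\bcal$ is formal, first over $\rr$ and then over $\qq$.

Let $K$ be a compact connected Lie group with Lie algebra $\mathfrak{k}$, acting
on a compact manifold $M$. The Cartan complex is the real cdga
\[
\Omega_K(M)=\big(\sym(\mathfrak{k}^*)\otimes\Omega(M)\big)^K,
\]
with $\mathfrak{k}^*$ in degree $2$ and differential
$d_K=d-\sum_a x^a\iota_a$. We recall Cartan's theorem, for which see
\cite{gst}. A principal $K$-bundle $P\to N$ with a connection and an
equivariant map $P\to M$ determine a map of cdgas
\begin{equation}\label{eq:cartan}
\Omega_K(M)\longrightarrow\Omega(N).
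\end{equation}
This map depends only on the isomorphism class of the data. It is natural for
pullback of bundles, for extension of the structure group, and for equivariant
maps of $M$. If $P=M\times E$, with $E$ an $n$-connected compact free
$K$-manifold, it is an isomorphism on cohomology in degrees below $n$.

For a compact smooth $G$-manifold $M$, put
\[
\ccal(M)(\sigma)=\Omega_{W_\sigma^0}(M^{t(\sigma)}).
\]
The maps of Lemma \ref{lem:torsor} make this contravariant in $\sigma$. Since
$W_\tau^0$ acts trivially on $\ccal(M)(\tau)$, it is a functor on $\fa^{\op}$.
The diagram $\ccal(*)$ consists of the rings of invariant polynomials on the
Lie algebras $\mathfrak{w}_\sigma$ of the $W_\sigma$, with zero differential.

The next proof uses the simplicial set of connections on a simplex. Its use as
a classifying object for Chern--Weil theory is taken from Freed and Hopkins
\cite{fh}.

\begin{theorem}\label{thm:derham}
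For compact smooth $G$-manifolds $M$, there is a zig-zag of quasi-isomorphisms
between $\ccal(M)$ and $C^*(M_h)\otimes\rr$. It is a zig-zag of strict diagrams
of real cdgas on $\fa^{\op}$, and it is natural for smooth $G$-maps.
\end{theorem}
\begin{proof}
Write $\sing$ for the smooth singular complex. We make $\ftop$ into a
simplicial category by applying $\sing$ to its morphism spaces. Define
\[
Y_M(\sigma)_k=\sing_k(M^{t(\sigma)})\times\Omega^1(\Delta^k;\mathfrak{w}_\sigma).
\]
Thus a $k$-simplex is a connection on the trivial $W_\sigma^0$-bundle over
$\Delta^k$, together with an equivariant map from the total space to
$M^{t(\sigma)}$.

We make $Y_M$ into a simplicial functor on $\ftop$. By Lemma \ref{lem:torsor},
a smooth map $\Delta^k\to\ftop(\sigma,\tau)$ can be written as
$s\mapsto w(s)g$, where $g$ is a fixed morphism and
$w\colon\Delta^k\to W_\tau^0$ is smooth. Let it act as follows. First extend
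the structure group along $c_g$ and compose with
$M^{t(\sigma)}\to M^{t(\tau)}$. Then apply the gauge transformation $w$.
Replacing $g$ by $w_0g$ changes the first operation by the constant gauge
transformation $w_0$, so the result is independent of the factorisation.
The action respects composition, because $gv=c_g(v)g$ for $v\in W_\sigma^0$,
and extension along $c_g$ carries the gauge transformation $v$ to $c_g(v)$.

The simplicial vector space $\Omega^1(\Delta^\bullet;\mathfrak{w}_\sigma)$ is
contractible, since forms extend from the boundary of a simplex. So the
projection $Y_M(\sigma)\to\sing M^{t(\sigma)}$ is a natural weak equivalence.
Hence the bar construction
\[
E_M(\sigma)=B\big(\fa(\pi(-),\sigma),\ftop,Y_M\big)
\]
is a strict functor on $\fa$ which represents $M_h$. It is natural in $M$.

Let $Z_M(\sigma)_k$ be the set of maps of real cdgas
$\ccal(M)(\sigma)\to\Omega(\Delta^k)$. This defines a functor $Z_M$ from $\fa$
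to simplicial sets. The maps \eqref{eq:cartan} give maps
$Y_M(\sigma)\to Z_M(\sigma)$. They are invariant under gauge transformations
and natural for extension of the structure group. So they form a simplicial
natural transformation $Y_M\to Z_M\circ\pi$, and therefore induce a natural map
$E_M\to Z_M$. Equivalently, we have a natural map of cdgas
\[
\chi\colon\ccal(M)(\sigma)\longrightarrow\Omega(E_M(\sigma)),
\]
where the target is the algebra of compatible smooth forms on the simplices of
$E_M(\sigma)$.

We check that $\chi$ is a quasi-isomorphism. Fix $\sigma$ and put
$K=W_\sigma^0$. By Proposition \ref{prop:borel}, the inclusion of the homotopy
orbits $Y_M(\sigma)_{hK}$ in $E_M(\sigma)$ is a weak equivalence. Choose an
$n$-connected compact free $K$-manifold $E$, and a connection on
$P=M^{t(\sigma)}\times E\to N=P/K$. A smooth simplex of $P$ trivialises the
pullback of this bundle to the simplex. So it determines a simplex of
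$Y_M(\sigma)$. This gives an equivariant map $\sing P\to Y_M(\sigma)$ over
$\sing M^{t(\sigma)}$, which is $n$-connected. In the diagram
\[
\sing N\longleftarrow(\sing P)_{hK}\longrightarrow Y_M(\sigma)_{hK}
\]
the left map is a weak equivalence and the right map is $n$-connected. By
construction, $\chi$ and the map \eqref{eq:cartan} for $P\to N$ have the same
pullback to the middle term. So $\chi$ is an isomorphism on cohomology in
degrees below $n$, and $n$ was arbitrary.

Finally, $E_M(\sigma)$ has finite-dimensional rational homology in each degree.
Hence the natural map $A_{PL}(E_M(\sigma))\otimes\rr\to\Omega(E_M(\sigma))$ is
a quasi-isomorphism, by the simplicial de Rham theorem
\cite[Sections 10 and 11]{fht}.
\end{proof}

For a single cdga of finite type, Sullivan proved that formality descends along
field extensions \cite[Section 12]{sul}. We need this for diagrams of arbitrary
size. We use his method of weights, with the grading automorphism replaced by
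the corresponding derivation, as in Kaledin's criterion \cite{lun}.

\begin{proposition}\label{prop:descent}
Let $A$ be a diagram of cdgas on a small category. If $A\otimes\rr$ is formal
as a diagram of real cdgas, then $A$ is formal. The zig-zag from $A$ to $H^*A$
may be chosen to induce the identity on cohomology.
\end{proposition}
\begin{proof}
We may assume that $A$ is cofibrant. Then $A_\rr=A\otimes\rr$ is cofibrant, and
every diagram is fibrant. So there is a quasi-isomorphism
$\phi\colon A_\rr\to L$, where $L$ has zero differential. It is necessarily
surjective. Let $e$ be the derivation of $L$ which multiplies $L^n$ by $n$.

Let $\varepsilon$ have degree zero, with $\varepsilon^2=0$. The map of
square-zero extensions
\[
1\oplus\varepsilon\phi\colon A_\rr\oplus\varepsilon A_\rr\longrightarrow
A_\rr\oplus\varepsilon L
\]
is an acyclic fibration. So the algebra map
$a\mapsto a+\varepsilon\,e\phi(a)$ from $A$ lifts through it. The lift has the
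form $a\mapsto a+\varepsilon\,\theta_\rr(a)$, where
$\theta_\rr\colon A\to A_\rr$ is a natural derivation which commutes with $d$
and satisfies $\phi\theta_\rr=e\phi$. Choose a $\qq$-linear map
$r\colon\rr\to\qq$ with $r(1)=1$. As $1\otimes r$ is a map of differential
$A$-modules, $\theta=(1\otimes r)\theta_\rr$ is a natural derivation of $A$
which commutes with $d$. It acts on $H^nA$ as multiplication by $n$.

We would like to decompose $A$ into generalised eigenspaces of $\theta$. To do
so we first enlarge it. Let $A'=A[[u]]\oplus A[[u]]\,du$, where $u$ has degree
zero and power series are taken degreewise. The inclusion $A\to A'$ is a
quasi-isomorphism, by integration in $u$. Extend $\theta$ to the derivation
$\theta'=\theta+\partial/\partial u$ of $A'$, which again commutes with $d$.
For every integer $n$, the operator $\theta'-n$ is surjective. Indeed the
equations $(k+1)a_{k+1}+(\theta-n)a_k=b_k$ for the coefficients of a power
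series can be solved recursively.

Put $A'_n=\bigcup_k\ker(\theta'-n)^k$. Surjectivity gives a short exact sequence
of complexes
\[
0\longrightarrow A'_n\longrightarrow A'\longrightarrow
A'[(\theta'-n)^{-1}]\longrightarrow0 .
\]
On cohomology, the second map is the projection of $H^*A$ onto
$\bigoplus_{m\neq n}H^mA$. Thus the cohomology of $A'_n$ is $H^nA$,
concentrated in degree $n$. Since $\theta'$ is a derivation, we also have
$A'_m\cdot A'_n\subseteq A'_{m+n}$.

Let $\tau_{\leqslant n}A'_n$ consist of the elements of $A'_n$ of degree less
than $n$, together with the cocycles of degree $n$. Then
$A''=\bigoplus_n\tau_{\leqslant n}A'_n$ is a subalgebra of $A'$. The
projections $\tau_{\leqslant n}A'_n\to H^nA$ define an algebra map
$A''\to H^*A$. We obtain natural quasi-isomorphisms
\[
A\longrightarrow A'\longleftarrow A''\longrightarrow H^*A ,
\]
and these induce the identity on cohomology.
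\end{proof}

\begin{theorem}\label{thm:formal}
There is an equivalence $C^*\bcal\simeq\rcal$ in $\fun(\fa^{\op},\calg_\qq)$
which induces the identity on cohomology.
\end{theorem}
\begin{proof}
Take $M$ to be a point in Theorem \ref{thm:derham}. Since $\ccal(*)$ has zero
differential, $C^*\bcal\otimes\rr$ is formal. Now apply Proposition
\ref{prop:descent}.
\end{proof}

\section{K\"ahler Manifolds}\label{sec:kahler}

We call a compact complex manifold with a holomorphic $G$-action a
\textbf{Hamiltonian K\"ahler $G$-manifold} if it has an invariant K\"ahler form
for which all the vector fields of the action are Hamiltonian. Examples are the
smooth invariant subvarieties of the projective space of a complex
representation, and all compact K\"ahler manifolds with $b_1=0$ and a
holomorphic action.

Suppose that a compact connected group $K$ acts holomorphically on $M$. We
bigrade $\Omega_K(M)\otimes\mathbb{C}$ by the types of forms, placing
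$\mathfrak{k}^*$ in bidegree $(1,1)$. Then $d_K=\partial_K+\bar\partial_K$, with
summands of bidegrees $(1,0)$ and $(0,1)$. The operator
$d^c_K=i(\bar\partial_K-\partial_K)$ is a derivation of the real algebra
$\Omega_K(M)$. The following lemma is due to Teleman \cite{tel} and Lillywhite
\cite{lil}. We include a proof.

\begin{lemma}\label{lem:ddc}
If $M$ is a Hamiltonian K\"ahler $K$-manifold, then the double complex
$C=\Omega_K(M)\otimes\mathbb{C}$ satisfies the $\partial\bar\partial$-lemma.
\end{lemma}
\begin{proof}
A bounded double complex satisfies the $\partial\bar\partial$-lemma if and only
if it is a direct sum of squares and a complex with zero differentials
\cite[Section 5]{dgms}. Squares are the free modules over the exterior algebra
on $\partial$ and $\bar\partial$, so sums of them are projective and injective.

Let $0\to D'\to D\to D''\to0$ be an exact sequence of bounded double complexes.
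Suppose that $D'$ and $D''$ satisfy the lemma and that the connecting
homomorphism in total cohomology is zero. We claim that $D$ satisfies the
lemma. After splitting off squares, we may assume that $D'$ and $D''$ have zero
differentials. The total differential of $D$ then factors through the
connecting homomorphism, so it vanishes. This proves the claim.

Let $F^aC$ be the part of polynomial degree at least $a$. The quotient
$F^aC/F^{a+1}C$ is a direct summand of
$\sym^a(\mathfrak{k}^*)\otimes\Omega(M;\mathbb{C})$ with its usual
differentials. It satisfies the lemma because $M$ is K\"ahler. Since the action
is Hamiltonian, Kirwan's theorem \cite[Proposition 5.8]{kir} gives an additive
isomorphism $H^*_K(M)\cong H^*(BK)\otimes H^*(M)$. So the spectral sequence of
the filtration degenerates at $E_1$. By the claim and induction, each $C/F^aC$
satisfies the lemma. This quotient agrees with $C$ in degrees below $2a$.
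\end{proof}

Let $\kcal$ be a skeleton of the category of Hamiltonian K\"ahler $G$-manifolds
and holomorphic $G$-maps. It is small, and the point is a terminal object.

\begin{proposition}\label{prop:kahler}
The diagram $(\sigma,M)\mapsto C^*(M_h(\sigma))$ on $(\fa\times\kcal)^{\op}$ is
formal over $\qq$.
\end{proposition}
\begin{proof}
Let $M\in\kcal$. Each component of $M^{t(\sigma)}$ is a compact K\"ahler
submanifold on which $W_\sigma^0$ acts holomorphically. The vector fields of
this action are restrictions of vector fields of $N_\sigma$ on $M$, so they are
Hamiltonian. Lemma \ref{lem:ddc} therefore applies to $\ccal(M)(\sigma)$. As in
\cite[Section 6]{dgms}, it shows that
\[
\big(\ccal(M)(\sigma),d\big)\longleftarrow(\ker d^c,d)\longrightarrow
(\ker d^c/\operatorname{im}d^c,0)
\]
are quasi-isomorphisms of cdgas. The morphisms of $\fa\times\kcal$ act through
holomorphic maps and homomorphisms of Lie algebras. They preserve the bigrading
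and so commute with $d^c$. Hence this zig-zag is natural in $(\sigma,M)$. Now
apply Theorem \ref{thm:derham} and Proposition \ref{prop:descent}.
\end{proof}

\section{Main Results}\label{sec:main}

Fix an equivalence $\rcal\simeq C^*\bcal$ as in Theorem \ref{thm:formal}. The
\textbf{model} $\acal(X)$ of a $G$-space $X$ is $C^*(X_h)$, regarded as an
$\rcal$-algebra through this equivalence. Its cohomology is
\[
H^*\acal(X)(\sigma)=H^*_{W_\sigma^0}\big(X^{t(\sigma)};\qq\big).
\]
We say that $X$ is \textbf{nilpotent of finite type} if every $X^H$ lies in
$\ncal$. In that case, rationalising each fixed set gives a $G$-space $X_\qq$,
and we call $X$ \textbf{rational} if $X\simeq X_\qq$.

\begin{theorem}\label{thm:main}
Let $G$ be a compact Lie group.
\begin{enumerate}
\item The functor $\acal$ is a contravariant equivalence from the
$\infty$-category of rational nilpotent $G$-spaces of finite type to the
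$\infty$-category of quasi-coherent $\rcal$-algebras of finite type.
\item If $X$ is any $G$-space and $Y$ is nilpotent of finite type, then
\[
\map_G(X,Y_\qq)\simeq\map_\rcal\big(\acal(Y),\acal(X)\big).
\]
\end{enumerate}
In particular, rational homotopy types of nilpotent $G$-spaces of finite type
correspond bijectively to quasi-isomorphism classes of quasi-coherent
$\rcal$-algebras of finite type.
\end{theorem}
\begin{proof}
Proposition \ref{prop:borel} identifies $G$-spaces with the diagrams over
$\bcal$ that are cartesian on top-preserving morphisms. The fibres of
$X_h\to\bcal$ are the fixed sets of $X$. The spaces $BW_\sigma^0$ are simply
connected and lie in $\ncal$. So Proposition \ref{prop:sullivan} applies, with
$\dcal=\fa$ and $\wcal$ the top-preserving morphisms. By (S2) we have
$(Y_\qq)_h\simeq(Y_h)_{(\qq)}$. This proves both statements with $C^*\bcal$ in
place of $\rcal$. Theorem \ref{thm:formal} identifies the two categories of
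algebras, and this identification preserves the conditions of Definition
\ref{def:model}.
\end{proof}

For a compact $G$-manifold, or any other finite $G$-CW complex, only a finite
part of the model is needed.

\begin{corollary}\label{cor:finite}
Let $I$ be a finite union of conjugacy classes of subgroups. The full
subcategory of $\fa$ on the flags with members in $I$ is equivalent to a finite
category. Let $X$ and $Y$ be $G$-CW complexes which are nilpotent of finite
type and have isotropy in $I$. Then $X_\qq\simeq Y_\qq$ if and only if
$\acal(X)$ and $\acal(Y)$ are quasi-isomorphic as $\rcal$-algebras on this
subcategory.
\end{corollary}
\begin{proof}
The proof of Proposition \ref{prop:flags} shows that there are finitely many
conjugacy classes of such flags. Let $\ocal_I\subseteq\ocal_G$ be the full
subcategory of orbits with isotropy in $I$. The proofs in section
\ref{sec:flags} apply unchanged to $\ocal_I$ and the flags in $I$. So by
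Proposition \ref{prop:sullivan}, the restricted models are quasi-isomorphic if
and only if $X_\qq$ and $Y_\qq$ have equivalent restrictions to $\ocal_I$.

Suppose that they do. Both $X$ and $Y$ are left Kan extensions of their
restrictions to $\ocal_I$, because their cells are. Left Kan extension is
computed by homotopy colimits, so it preserves objectwise rational homology
equivalences. Thus $X$ and $Y$ are joined by a zig-zag of rational
equivalences. Localising every fixed set at rational homology gives
$X_\qq\simeq Y_\qq$. The converse is clear.
\end{proof}

The nilpotence hypothesis can be relaxed by working over a fixed system of
fundamental groupoids. Let $\Pi$ be a contravariant functor from the homotopy
category of $\ocal_G$ to small groupoids. Let $B\Pi$ be the $G$-space whose
fixed sets are the classifying spaces of these groupoids. Let $\fa^\Pi$ be the
Grothendieck construction of the functor $\sigma\mapsto\Pi(G/t(\sigma))$ on
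$\fa$. We pull back $\rcal$, and the class of top-preserving morphisms, to this
ordinary category.

\begin{theorem}\label{thm:pi}
Consider the $G$-maps $X\to B\Pi$ such that, for every $H$, all homotopy fibres
of $X^H\to(B\Pi)^H$ lie in $\ncal_\qq$. Their $\infty$-category is
contravariantly equivalent to that of quasi-coherent $\rcal$-algebras of finite
type on $\fa^\Pi$.
\end{theorem}
\begin{proof}
Taking homotopy fibres identifies diagrams on $\ftop$ over $B\Pi\circ\ell$ with
diagrams on $\ftop\times_{\fa}\fa^\Pi$. Since $B\Pi\circ\ell$ inverts the
top-preserving morphisms, a diagram over it inverts them if and only if its
diagram of fibres does. The projection
$\ftop\times_{\fa}\fa^\Pi\to\fa^\Pi$ is the left fibration classified by the
pullback of $\bcal$. Now argue as in Proposition \ref{prop:borel}, apply
Proposition \ref{prop:sullivan} with $\dcal=\fa^\Pi$, and pull back the
equivalence of Theorem \ref{thm:formal}.
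\end{proof}

For example, let $X$ be a based $G$-space with connected fixed sets. The groups
$\pi_1(X^H)$ form such a functor $\Pi$, and the fibres of $X\to B\Pi$ are the
universal covers of the fixed sets. If these covers lie in $\ncal$, then
Theorem \ref{thm:pi} describes the fibrewise rationalisation of $X$, with no
restriction on the fundamental groups.

We end with the application to K\"ahler geometry.

\begin{theorem}\label{thm:kahler}
The equivalence $\rcal\simeq C^*\bcal$ can be chosen so that every Hamiltonian
K\"ahler $G$-manifold $M$ has a quasi-isomorphism of $\rcal$-algebras
\[
\acal(M)\simeq\Big(\sigma\mapsto H^*_{W_\sigma^0}\big(M^{t(\sigma)};\qq\big)\Big),
\]
natural for holomorphic $G$-maps. Consequently, two such manifolds whose fixed
components are all nilpotent are rationally $G$-equivalent if and only if these
diagrams of cohomology rings are isomorphic as $\rcal$-algebras.
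\end{theorem}
\begin{proof}
Take the zig-zag given by Proposition \ref{prop:kahler}, chosen to induce the
identity on cohomology. Its restriction to the terminal object of $\kcal$ is an
equivalence $C^*\bcal\simeq\rcal$, and we use this one to define $\acal$.
Naturality for the maps $M\to*$ then makes the zig-zag for $M$ an equivalence
of $\rcal$-algebras. The last statement follows from Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
The real comparison in Theorem \ref{thm:derham} involves no choices. The
rational one is constructed using a retraction $\rr\to\qq$, and we do not claim
that it recovers the Chern--Weil map after extension of scalars. Nor have we
developed minimal models for $\rcal$-algebras, as \cite{tri} and \cite{scu} do
for finite groups and the circle. None of the results above depends on them.
\end{remark}

\end{document}
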